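\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\hx}{\hat x}
\newcommand{\hm}{\hat\mu}
\newcommand{\ha}{\hat\alpha}
\newcommand{\eps}{\varepsilon}

\title{Renormalization fixed points of arbitrary order\\ and real degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study fixed points of the $m$-th order Feigenbaum--Cvitanovi\'c operator on even unimodal maps whose critical point has real degree $d>1$. Breden, Gonzalez and Mireles James proved existence, local uniqueness and enclosures for selected kneading words, with $d=2$, $m\le10$ and with $d=4$, $m\le3$.

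We prove three extensions, without computer assistance. First, for every order and every kneading word, a locally unique fixed point exists at all real degrees outside a discrete set. Second, for every real degree and asymptotically almost every kneading word, the fixed point is unique in the Epstein class and hyperbolic, and its universal constants are determined up to an exponentially small relative error. They satisfy the asymptotic relation predicted by Delbourgo and Kenny. Third, for $d=2$ we give explicit enclosures at every order $m\ge11$. Uniqueness for all degrees and all words at once remains open.
\end{abstract}

\section{Introduction}

This paper deals with even unimodal maps $f(x)=F(|x|^d)$, normalized by $f(0)=1$, which solve the Feigenbaum--Cvitanovi\'c equation
\begin{equation}\label{eq:FC}
f^m(\alpha x)=\alpha f(x),\qquad \alpha=f^m(0),\qquad -1\le x\le 1 .
\end{equation}
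Here $f^m$ is the $m$-th iterate. We call the integer $m\ge2$ the \emph{order} and the real number $d>1$ the \emph{degree}. The solutions are the fixed points of the renormalization operator $f\mapsto\alpha^{-1}f^m(\alpha\,\cdot)$. We work in the class customary for non-integer degrees.

\begin{definition}
For an open interval $J$, put $\C_J=(\C\setminus\R)\cup J$. A function is \emph{Herglotz on $J$} if it is holomorphic on $\C_J$, real on $J$, and maps the upper half-plane into itself. Its negative is then \emph{anti-Herglotz}. We call $f(x)=F(|x|^d)$ an \emph{Epstein map} if, for some $\beta>1$, the inverse $U=F^{-1}$ is anti-Herglotz on a neighborhood of $[-\beta,\beta]$, with $U(1)=0$ and $U(-\beta)=\beta^d$. We always take the least such $\beta$.
\end{definition}

Such a map sends $[-\beta,\beta]$ into itself and fixes $-\beta$.

\begin{definition}
A \emph{kneading word of order $m$} is the itinerary $\sigma=\sigma_1\cdots\sigma_{m-1}\in\{L,R\}^{m-1}$ of the critical value of a real map $1-\mu x^2$ whose critical point has exact period $m$. We identify $L=-1$ and $R=+1$. A \emph{fixed point of type $\sigma$} is an Epstein map solving \eqref{eq:FC}, with $0<|\alpha|<1$, such that for $1\le j<m$ the interval $K_j=f^j(K_0)$ has sign $\sigma_j$ and is disjoint from $K_0=[-|\alpha|,|\alpha|]$.
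\end{definition}

\begin{remark}[Terminology]
The \emph{spectrum} of a fixed point is that of the linearized operator at fixed degree (Section~\ref{sec:operator}). The fixed point is \emph{nondegenerate} if $1$ is not in its spectrum. It is then locally unique and depends analytically on $d$. It is \emph{hyperbolic} if its spectrum consists of a simple eigenvalue $\lambda$ with $|\lambda|>1$ and a compact subset of the open unit disk. The numbers $\alpha$ and $\lambda$ are the \emph{universal constants}. As in \cite{BGM}, $\mathcal E_\rho$ is the Bernstein ellipse with foci $\pm1$ and sum of semi-axes $\rho$. The space $X_\rho$ consists of the real even functions analytic inside $\mathcal E_\rho$ and continuous up to its boundary.
\end{remark}

The main theorem of Breden, Gonzalez and Mireles James \cite{BGM} provides, for $d=2$ and $m=2,\dots,10$, a locally unique fixed point in $X_2$, with enclosures of the function and of $\alpha$ and $\lambda$. Our first theorem extends existence and local uniqueness to all orders, all words, and all but countably many real degrees.

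\begin{theorem}[Every kneading word]\label{thm:words}
For each kneading word $\sigma$, of any order, there is a set $E_\sigma$ with no accumulation point in $(1,\infty)$ such that, for every real $d>1$ outside $E_\sigma$, the number of nondegenerate fixed points of type $\sigma$ and degree $d$ is finite and odd. In particular, outside one countable set of degrees, every word of every order has a locally unique fixed point.
\end{theorem}

The second theorem has no exceptional degrees, and its uniqueness statement is global. It concerns the \emph{regular} words, defined by three combinatorial conditions in Definition~\ref{def:regular}.

\begin{theorem}[Every degree]\label{thm:degrees}
For large $m$, the regular words include $RL^{m-2}$ and all but a proportion $O((\log m)^{10}/m)$ of the kneading words of order $m$. For every real $d>1$ there are $c>0$ and $m_0$ such that the following holds for every regular word $\sigma$ of order $m\ge m_0$.
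\begin{enumerate}
\item There is exactly one fixed point of type $\sigma$ and degree $d$. It is hyperbolic, with $\lambda>e^{cm}$ and the rest of the spectrum in $\{|z|\le e^{-cm}\}$.
\item Let $q(x)=1-\hm|x|^d$ have a critical point of period $m$ with itinerary $\sigma$, and put $D_j=(q^j)'(1)$. Then $F$ is holomorphic on $\{|t|<e^{cm}\}$, where $|F(t)-1+\hm t|\le e^{-cm}$, and
\[
|\alpha|=\frac{1+O(e^{-cm})}{|D_{m-1}|^{1/(d-1)}},\qquad
\lambda|\alpha|^d=\frac{d-1}{d}\sum_{j=1}^{m-1}\frac{q^j(0)}{D_{j-1}}+O(e^{-cm}).
\]
\item As $m\to\infty$, uniformly over regular words, $\lambda|\alpha|^d\to\dfrac{2d-2}{2d-1}$.
\end{enumerate}
\end{theorem}

The third theorem is fully explicit, and begins at the order where \cite{BGM} stops.

\begin{theorem}[Enclosures beyond order ten]\label{thm:explicit}
Let $d=2$ and $m\ge11$. The fixed point $f_m$ of type $RL^{m-2}$ is holomorphic on $\{|z|<2^m/51\}$, so it belongs to $X_\rho$ with $\rho=2^{m-5}$. It satisfies
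\[
\sup_{z\in\mathcal E_2}|f_m(z)-(1-2z^2)|\le\frac{700}{4^m},\qquad
\Big|\frac{4^m\alpha_m}{2\pi}+1\Big|\le\frac{1300\,m}{4^m},\qquad
\Big|\frac{6\pi^2\lambda_m}{16^m}-1\Big|\le\frac{4000\,m}{4^m},
\]
and the rest of its spectrum lies in $\{|z|\le34000\,m\,4^{-m}\}$.

More generally, for real $d\ge2$, there is a hyperbolic fixed point of type $RL^{m-2}$, with the enclosures of Theorem~\ref{thm:NK} around $1-2|x|^d$, whenever
\[
(m-1)(2d)^{-(m-1)/(d-1)}\le 1/85000 .
\]
For $d=4$ this holds for all $m\ge22$.
\end{theorem}

Together with \cite{BGM}, this gives a quadratic fixed point in $X_2$ with explicit enclosures at every order. The authors of \cite{BGM} ask for an explicit order beyond which the asymptotic results of Eckmann, Epstein and Wittwer \cite{EEW} apply. Theorem~\ref{thm:explicit} shows that $m\ge11$ suffices.

In outline, the proofs run as follows. For Theorem~\ref{thm:words}, we show that the fixed points of a given type form a real analytic set, proper over the $d$-axis. The parity of the number of nondegenerate points then cannot change, and at $d=2$ there is exactly one. The other two theorems rest on a Newton--Kantorovich criterion, Theorem~\ref{thm:NK}, whose hypotheses involve only one finite orbit of a power map. We run this orbit backwards, so that errors are damped, and the criterion improves as $m$ grows. For global uniqueness, we use real bounds to force every fixed point of regular type into the range of the criterion.

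\begin{remark}[What is not proved]
The natural conjecture is that every pair $(d,\sigma)$ has exactly one fixed point, and that it is hyperbolic. We do not prove this. Theorem~\ref{thm:words} gives neither global uniqueness nor hyperbolicity, and does not locate $E_\sigma$. Theorem~\ref{thm:degrees} omits a vanishing proportion of the words, and its $m_0$ is not explicit.
\end{remark}

\subsection{Earlier work on renormalization fixed points}

Computer assisted proofs in this subject begin with Lanford \cite{La}; see \cite{BOT,BGM} for recent work. For even integer degrees, uniqueness and hyperbolicity are known through the work of Sullivan \cite{Su}, McMullen \cite{Mc}, Lyubich \cite{Ly} and Avila--Lyubich \cite{AL}. At those degrees only our quantitative statements are new. The quadratic case of $RL^{m-2}$, for unspecified large $m$, goes back to \cite{EEW}.

For arbitrary real $d>1$, Martens \cite{Ma} proved existence for every word. Epstein \cite{Ep} gave another proof for $RL^{m-2}$, and observed that the evidence points to uniqueness. Theorem~\ref{thm:degrees} confirms this for large $m$. To our knowledge, local uniqueness at other degrees was previously known only in two perturbative regimes: period doubling with $d$ near $1$ \cite{CEL}, and $d$ near an even integer, with a closeness depending on the combinatorics \cite{CS,GY}. The limit in Theorem~\ref{thm:degrees}(3) was derived formally, and tested numerically, by Delbourgo and Kenny \cite{DK}.

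Several of our tools are borrowed. The inverse formulation by Herglotz functions is Epstein's, and analytic dependence of the operator on $d$ is the basis of \cite{CS,GY}. Lemma~\ref{lem:real} is a version of the shortest interval argument \cite{Su,MS,LvS}, and the Herglotz property of analytic fixed points goes back to \cite{Su}. The parity argument is in the spirit of analytic global bifurcation theory \cite{Da,BT}.

\subsection{Classical results used}

\begin{itemize}
\item[(H)] Let $h$ be Herglotz on $J\supset(x-\varrho,x+\varrho)$. There is a probability measure $\nu$ on $[-1/\varrho,1/\varrho]$ with
\[
h(x+w)-h(x)=h'(x)\int\frac{w}{1-sw}\,d\nu(s).
\]
In particular $|h''(x)/h'(x)|\le2/\varrho$. The map $h$ sends the disk with diameter $I\subset J$ into the disk with diameter $h(I)$. If $K\subset T\subset J$ are intervals and $T^\pm$ are the components of $T\setminus K$, then $h$ does not decrease the cross-ratio $|T^-||T^+|/(|K||T|)$. By Loewner's theorem, a nonconstant real analytic function with positive semidefinite kernel $(h(x)-h(y))/(x-y)$ is Herglotz. See \cite{Do,MS}.
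\item[(K)] There are $(1+o(1))2^{m-1}/m$ kneading words of order $m$. For each of them, $(\sigma R)^\infty$ is maximal among its shifts in the unimodal order. For every $d>1$, each word is realized by a periodic critical point of some map $1-\hm|x|^d$ with $1\le\hm<2$. See \cite{MSS,CE}.
\item[(S)] For $d=2$, each kneading word has exactly one fixed point, and it is hyperbolic \cite{Su,Mc,Ly}. See also \cite{MS,FMP}.
\end{itemize}

Section~\ref{sec:setup} rewrites \eqref{eq:FC} in terms of inverse branches, and Section~\ref{sec:apriori} derives estimates valid for all fixed points. The criterion is stated in Section~\ref{sec:NK} and proved in Sections~\ref{sec:bounds} and~\ref{sec:eig}. The three theorems are proved in Section~\ref{sec:results}. The appendix counts the regular words.

\section{Setup}\label{sec:setup}

Let $f$ be a fixed point of type $\sigma$, and put $x_j=f^j(0)$. If $x_2\le-1$, then $x_j\le-1$ for all $j\ge2$, contradicting $|\alpha|<1$. So $[x_2,1]$ is invariant, and $x_{m^n}=\alpha^n$ tends to $0$ without vanishing. This forces $x_2<0$. It also rules out a fixed point $-b\in[-1,0)$, since $[x_2,-b]$ would then be invariant. Hence $f(x)>x$ on $(-\beta,0]$, and every orbit in $(-\beta,\beta)$ enters $[x_2,1]$.

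Equation \eqref{eq:FC} extends to $[-\beta,\beta]$ by analytic continuation. Indeed, at a first point $x\in(1,\beta)$ where some $f^j(\alpha x)$ with $1\le j<m$ vanished, the left side would have zero derivative and the right side would not.

Let $u=U^{1/d}$, and define the backward orbit of $z$ by
\[
y_m(z)=z,\qquad y_j(z)=\sigma_j\,u(y_{j+1}(z))\quad(1\le j<m).
\]
With $Y_j(y)=y_j(\alpha y)$, equation \eqref{eq:FC} reads
\begin{equation}\label{eq:inv}
y_1(\alpha)=1,\qquad U=|\alpha|^{-d}\,U\circ Y_1 .
\end{equation}
Differentiating at $1$ gives
\begin{equation}\label{eq:alpha}
|\alpha|^d\,(f^{m-1})'(1)=\alpha .
\end{equation}

Define open intervals by $T_1=(-\beta,\beta)$ and $T_{j+1}=f(\{x\in T_j:\sigma_jx>0\})$. Each $y_j$ is Herglotz or anti-Herglotz on $T_m$, and maps it into $T_j$. So \eqref{eq:inv} extends $U$ to an anti-Herglotz function on
\[
J:=T_m/\alpha .
\]
Finally, put $B_j=f^j([0,|\alpha|\beta])\supset K_j$ for $1\le j\le m$. Note that $B_m=\alpha[-\beta,1]$ has $0$ in its interior.

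\begin{lemma}\label{lem:T}
The intervals $B_1,\dots,B_m$ have disjoint interiors, and for $j<m$ the interval $B_j$ misses $(-|\alpha|\beta,|\alpha|\beta)$. Moreover $B_j\subset\overline{T_j}$, and each end of $T_j$ is $\pm\beta$ or a point $x_i$ with $1\le i<j$. In the latter case $B_i\subset\overline{T_j}$, and $\sigma_{j-i+l}=\sigma_l$ for $1\le l<i$.
\end{lemma}

\begin{proof}
Suppose that $|x|<\beta$, $1\le j<m$ and $|f^j(\alpha x)|<|\alpha|\beta$. For large $n$, the point $f^{j+mn}(\alpha x)$ lies in both $K_j$ and $K_0$, which is impossible. If $B_i$ and $B_j$ overlapped, with $i<j\le m$, then so would $B_{m-j+i}$ and $B_m$. This proves the first sentence. The same argument shows that $K_1,\dots,K_m$ are disjoint.

The rest follows by induction on $j$. A new end appears only when $T_j$ is cut at $0$. The closure of the retained part then contains $B_j$, hence half of $[-|\alpha|\beta,|\alpha|\beta]$. So $T_{j+1}$ has the end $x_1$, and $B_1\subset\overline{T_{j+1}}$. An end $x_l$ of $T_j$ survives the next step, together with $B_l$, exactly when $\sigma_l=\sigma_j$.
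\end{proof}

The map $f$ also solves \eqref{eq:FC} with $(m^n,\alpha^n)$ in place of $(m,\alpha)$. The corresponding intervals $K_j$ miss the central one, by induction on $n$. So Lemma~\ref{lem:T} holds at each order $m^n$.

\section{A priori estimates}\label{sec:apriori}

\subsection{Real bounds and compactness}

\begin{lemma}\label{lem:real}
Let $\gamma=(4/3)^{1/d}$. Every fixed point satisfies $\max_{x\in B_j}|x|\ge\gamma|\alpha|\beta$ for $1\le j<m$, and $J\supset(-\gamma\beta,\gamma\beta)$. Moreover $\beta\le C$, and $1/C\le|U'|\le C$ on $[-\beta,\beta]$, where $C$ is a locally bounded function of $d$ alone.
\end{lemma}

\begin{proof}
We work at order $p=m^n$ with $n\to\infty$, and write $B'_l$ for the corresponding intervals. They lie in $[x_2,1]$, with $B_1'$ rightmost and $B_2'$ leftmost. We claim that the left end of each $B_l'$ with $l\ne1$ is at distance at least $(4/3-o(1))|B_1'|$ from $1$. Let $B_i'$ be a shortest of the $p$ intervals.

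If $i=1$, the claim is clear. If $i=2$, it follows by applying $f$, whose distortion on shrinking neighborhoods of $1$ tends to $1$.

If $i\ge3$, let $T$ be the convex hull of $B_i'$ and its two neighbors. The cross-ratio of $B_i'$ in $T$ is at least $1/3$. By Lemma~\ref{lem:T}, $f^{i-1}$ maps an interval $T'\supset B_1'$ monotonically onto $T$. By (H), $T'$ extends at least $|B_1'|/3$ to the left of $B_1'$. No $B_l'$ with $l\ne1$ lies in the interior of $T'$. Indeed, monotonicity would force $l+i-1\le p$, and then $B'_{l+i-1}$ would lie in the interior of $T$. This proves the claim.

For $l<p$, the end of $B_l'$ farthest from $0$ is mapped to the left end of $B'_{l+1}$. Take $l=jm^{n-1}$, so that $B_l'=\alpha^{n-1}B_j$. As $1-f(x)\sim|F'(0)||x|^d$ near $0$, the claim gives $\max_{B_j}|x|^d\ge\frac43(|\alpha|\beta)^d$.

The inclusion for $J$ now follows from Lemma~\ref{lem:T}. By (H), $U'$ has bounded distortion on $[-\beta,\beta]$. Since $U(x_2)-U(1)=1$ and $1<1-x_2<2$, the bounds on $U'$ follow. Finally $\beta^d=U(-\beta)\le C(1+\beta)$, which bounds $\beta$.
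\end{proof}

\begin{lemma}\label{lem:compact}
Let $f_n$ be fixed points of one type $\sigma$, with degrees $d_n\to d>1$. Along a subsequence, $U_n$ converges to the inverse function $U$ of a fixed point of type $\sigma$ and degree $d$, locally uniformly on $\{|y|<\gamma\beta\}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:real} and (H), we may assume that $\beta_n\to\beta_\infty$ and $\alpha_n\to\alpha$, and that $U_n$ converges to a function anti-Herglotz on $(-\gamma\beta_\infty,\gamma\beta_\infty)$. We have $|\alpha|\le1/\gamma$, and $\alpha\ne0$ by \eqref{eq:alpha}. Equation \eqref{eq:FC} passes to the limit.

If $\beta_\infty=1$, then $f(1)=f(-1)=-1$ and $\alpha=-1$, which is false. So $\beta_\infty>1$. Each $K_j$ with $1\le j<m$ misses $(-|\alpha|\beta_\infty,|\alpha|\beta_\infty)$, and hence misses $K_0$.
\end{proof}

\subsection{The renormalization operator}\label{sec:operator}

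Given a fixed point, choose a disk $\Delta=\{|y|<\beta'\}$ with $\beta<\beta'<\gamma\beta$. By (H), the maps $Y_j$ send a neighborhood of $\overline\Delta$ into $\{|y|<\beta\}$. For nearby complex $d$, and nearby $U\in H^\infty(\Delta)$ with $U(1)=0$, define $\alpha$ implicitly by $y_1(\alpha)=1$ and set
\[
\RR U=|\alpha|^{-d}\,U\circ y_1(\alpha\,\cdot).
\]
Here $|\alpha|^d$ is continued analytically. This is the renormalization operator in the coordinate $U$. It is holomorphic in $(d,U)$, and $D\RR$ is compact because $\RR U$ extends beyond $\overline\Delta$.

The value of $D\RR\,v$ at $y$ involves $v$ only at the points $Y_j(y)$ and $x_j$. The maps $Y_j$ preserve $[x_2,1]$ and contract the hyperbolic metric of $\C_J$. Therefore a generalized eigenvector with nonzero eigenvalue which is analytic near $[x_2,1]$ extends to $\C_J$, and to any disk that the $Y_j$ map compactly into itself. The nonzero spectrum is thus independent of the domain. It is also unchanged on passing to the coordinate $F$. For $d=2$ it is the spectrum considered in (S) and in \cite{BGM}.

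\subsection{Persistence of the Epstein class}

\begin{lemma}\label{lem:open}
Every real fixed point of $\RR$ sufficiently close to a fixed point of type $\sigma$, with possibly different degree, is again a fixed point of type $\sigma$.
\end{lemma}

\begin{proof}
The conditions on the $K_j$ are open. We must show that $\beta$ and the Herglotz property persist.

Let $e<-\beta$ be the left end of $J$, and let $x_*=u(e^+)$. By \eqref{eq:inv}, $|\alpha|x_*\le u(0)<1$, and $f^m$ is monotone on $\alpha(-x_*,0)$. We claim that $x_*\le|e|$. This is clear if $\alpha e=\pm\beta$. Otherwise $\alpha[e,0)$ contains some $B_i$ with $i<m$, on which $f^m$ is not monotone, and the claim follows again.

So the Herglotz map $-u$ sends $(e,1)$ into $(e,0)$. By the Schwarz lemma, its derivative at its fixed point $-\beta$ is less than $1$. This fixed point therefore persists.

Now let $U$ and $Y_j$ refer to the nearby solution. For real analytic $h$ without critical points, put
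\[
\Psi_h(x,y)=\log\Big|\frac{h(x)-h(y)}{x-y}\Big|,\qquad \Gamma_h=\partial_x\partial_y\Psi_h .
\]
Then $\Gamma_{g\circ h}=h^*\Gamma_g+\Gamma_h$, where $h^*\Gamma(x,y)=\Gamma(h(x),h(y))h'(x)h'(y)$. For $h(t)=t^{1/d}$ and $s=\log(t/t')$, we have
\[
tt'\,\Gamma_h(t,t')=\frac1{4d^2\sinh^2(s/2d)}-\frac1{4\sinh^2(s/2)} .
\]
The Fourier transform of the right side is $\pi\xi(\coth\pi\xi-\coth\pi d\xi)\ge0$, so this kernel is positive semidefinite. Hence \eqref{eq:inv} gives $\Gamma_U\succeq\sum_{j=1}^mY_j^*\Gamma_U$, as kernels on $I=[x_2,1]$. Iterating,
\[
\Gamma_U\succeq\sum_wY_w^*\Gamma_U,
\]
where $Y_w$ runs over the compositions of $n$ of the maps $Y_j$.

These maps send $\Delta$ compactly into itself. So the $Y_w$ have uniformly bounded distortion on $I$, and $\max_w\sup_I|Y_w'|\to0$. The intervals $Y_w(I)\subset I$ are disjoint, so $\sum_w\sup_I|Y_w'|$ is bounded. The right side therefore tends to $0$, and $\Gamma_U\succeq0$.

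Integrating in both variables shows that $\Psi_U(x,y)-\Psi_U(x,1)-\Psi_U(1,y)+\Psi_U(1,1)$ is positive semidefinite. By Schur's product theorem, so is $e^{\Psi_U}$. By Loewner's theorem, $U$ is anti-Herglotz.
\end{proof}

\section{Fixed point reformulation}\label{sec:NK}

Let $m\ge3$, $7/5\le\hm\le2$ and $q(x)=1-\hm|x|^d$. A \emph{reference orbit} for $\sigma$ consists of nonzero points $\hx_1,\dots,\hx_{m-1}\in[-1,1]$ with signs $\sigma_j$, together with $\hx_m=0$, such that $q(\hx_j)=\hx_{j+1}$. We do not require $\hx_1=1$. Put $D_j=q'(\hx_1)\cdots q'(\hx_j)$, with $D_0=1$, and
\begin{gather*}
\theta_j=\frac{\hx_j}{D_{j-1}},\qquad \Theta=\sum_{j=1}^{m-1}\theta_j,\qquad \chi=\frac1{|\Theta|}\sum_{j=1}^{m-1}|\theta_j|,\\
N=\sum_{1\le j\le i<m}\Big|\frac{\theta_i}{\theta_j}\Big|,\qquad P=\sum_{j=1}^{m-1}\Big|\frac{\theta_{m-1}}{\theta_j}\Big|,\qquad \kappa=\max\Big(1,\frac1{d-1}\Big),\\
a=|D_{m-1}|^{-1/(d-1)},\qquad \ha=a\operatorname{sign}D_{m-1},\qquad \hat\lambda=\frac{d-1}d\,\Theta\,a^{-d},\qquad \eps=\kappa\chi^2NPa .
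\end{gather*}
Note that $N\ge2$ and $N\ge P\ge1$. From $xq'(x)=-d(1-q(x))$ we obtain
\begin{equation}\label{eq:theta}
\frac{\theta_j}{\theta_{j-1}}=-\frac{\hx_j}{d(1-\hx_j)},\qquad |\theta_{m-1}|=\frac d{|D_{m-1}|}.
\end{equation}
We look for solutions of the form
\begin{equation}\label{eq:G}
U(y)=\hm^{-1}(1-y)e^{G(y)},\qquad G\in H^\infty(\{|y|<4\}),
\end{equation}
and write $\|G\|$ for the supremum norm.

\begin{theorem}\label{thm:NK}
Assume that $\Theta\ne0$ and that
\[
\eps\le\frac1{30000},\qquad \min_{j<m}|\hx_j|\ge2a,\qquad d(1-\hx_1)\le2|\Theta|Pa .
\]
Then there is a fixed point of type $\sigma$ and degree $d$ with the following properties.
\begin{enumerate}
\item[(i)] $F$ is holomorphic for $|t|<1/(300Pa)$, where $|F(t)-1+\hm t|\le(37\chi+10|t|)\,|t|\,Pa$.
\item[(ii)] $|\log(\alpha/\ha)|\le110\eps$.
\item[(iii)] It is hyperbolic, $\lambda$ is real, $|\lambda/\hat\lambda-1|\le350\eps$, and the rest of the spectrum lies in $\{|z|\le3000\eps\}$.
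\item[(iv)] It is the only fixed point of type $\sigma$ and degree $d$, of the form \eqref{eq:G}, for which
\begin{equation}\label{eq:large}
4P|\alpha|+N\|G\|\le\frac1{200\kappa\chi}.
\end{equation}
\end{enumerate}
\end{theorem}

We now define the map to be contracted. Let $y_j(z,G)$ be the backward orbit of $z$ under \eqref{eq:G}, using the branches close to $\hx_j$. Put $W(z)=U(y_1(z,G))$, and define $H$ by
\[
W'(z)=-\frac{e^{H(z,G)}}{\hm D_{m-1}},\qquad H(0,0)=0 .
\]
Split $G=s+g$, with $s=G(1)$. We set $\TT(\alpha,s,g)=(\tilde\alpha,\tilde s,\tilde g)$, where
\begin{gather*}
\tilde\alpha=\ha\exp\frac{H(\alpha,G)-s}{d-1},\qquad
\tilde s=s-\frac d\Theta\big(y_1(\alpha,G)-1\big),\\
\tilde g(y)=\log\int_0^1\exp\big(H(\alpha+r\alpha(y-1),G)-H(\alpha,G)\big)\,dr .
\end{gather*}
By construction,
\begin{equation}\label{eq:W}
W(\alpha y)-W(\alpha)=\alpha W'(\alpha)(y-1)e^{\tilde g(y)} .
\end{equation}
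If $y_1(\alpha,G)=1$, then $W(\alpha)=0$, and \eqref{eq:W} shows that $\RR$ acts on $G$ by
\begin{equation}\label{eq:RG}
\RR G=H(\alpha,G)-(d-1)\log(\alpha/\ha)+\tilde g .
\end{equation}
Thus the real fixed points of $\TT$ are exactly the solutions of \eqref{eq:inv} in its domain. The sign of $\alpha$ in such a solution agrees with that of $\ha$, by \eqref{eq:alpha}.

\section{Bounds in Theorem~\ref{thm:NK}}\label{sec:bounds}

\subsection{The backward orbit}

We give pairs $(z,G)$ the norm $\tau=P|z|+N\|G\|$.

\begin{lemma}\label{lem:orbit}
On the ball $\tau<1/20$, the maps $y_j$ and $H$ are holomorphic. For $j<m$ we have $y_j=\hx_je^{\zeta_j}$, with $\sum_j|\zeta_j|\le1.2\tau$. Moreover $|H|\le3\tau$, and
\begin{equation}\label{eq:Dy}
\partial_zy_1=\frac{e^{\eta_0}}{D_{m-1}},\qquad D_Gy_1[v]=\frac1d\sum_{j=1}^{m-1}\theta_je^{\eta_j}v(y_{j+1}),\qquad|\eta_j|\le3\tau .
\end{equation}
Finally, $\|DH\|\le4$ for $\tau\le1/80$, and $\|D^2H\|\le300$ for $\tau\le1/200$.
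\end{lemma}

\begin{proof}
Put $\omega_j=(y_{j+1}-\hx_{j+1})/(1-\hx_{j+1})$ and $t_j=|\omega_j|+\|G\|$. Then $\omega_{m-1}=z$, and the branches are given by
\[
d\,\zeta_j=\log(1-\omega_j)+G(y_{j+1}).
\]
Hence $|\zeta_j|\le-d^{-1}\log(1-t_j)$ and $|e^{\zeta_j}-1|\le t_j/(d(1-t_j))$. By \eqref{eq:theta},
\[
t_{j-1}\le\|G\|+\Big|\frac{\theta_j}{\theta_{j-1}}\Big|\frac{t_j}{1-t_j}.
\]
Without the factor $1/(1-t_j)$, this recursion has a solution $t_j^0$ with $\sum_jt_j^0=\tau$, by the definitions of $N$ and $P$. Downward induction gives $t_j\le t_j^0/(1-\sum_{i>j}t_i)$ and $\sum_{i\ge j}t_i\le1.1\tau$. So the recursion is well defined, $|y_j|\le1.06$, and the bound on the $\zeta_j$ holds.

Next, $\partial y_j/\partial y_{j+1}=w_j/q'(\hx_j)$, where
\[
w_j=(1-\omega_j)^{1/d-1}\,e^{G(y_{j+1})/d}\,\big(1-(1-y_{j+1})G'(y_{j+1})\big).
\]
The Schwarz--Pick lemma gives $|(1-y)G'(y)|\le0.56\|G\|$ for $|y|\le1.06$. So $|\log w_j|\le1.6t_j$, and likewise $|\log(-\hm U'(y_1))|\le1.6\|G\|\le0.8\tau$. The chain rule now gives $|H|\le3\tau$ and \eqref{eq:Dy}, with $\eta_j=\zeta_j+\sum_{i<j}\log w_i$ for $j\ge1$.

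The last two bounds are Cauchy estimates, since $|H|\le3/20$ on the ball.
\end{proof}

\subsection{Contraction}

\begin{lemma}\label{lem:Tbounds}
On the convex set \eqref{eq:large}, with $\tau=P|\alpha|+N\|G\|$, the map $\TT$ and its differential satisfy
\begin{align*}
|\log(\tilde\alpha/\ha)|&\le3.5\kappa\tau, & |\delta\tilde\alpha|&\le4.5\kappa|\tilde\alpha|\,(P|\delta\alpha|+N\|\delta G\|),\\
\|\tilde g\|&\le11P|\alpha|, & \|\delta\tilde g\|&\le21P|\delta\alpha|+800PN|\alpha|\,\|\delta G\|,
\end{align*}
and
\begin{align*}
|\delta\tilde s|&\le3.1\chi\tau|\delta s|+1.02\chi(\|\delta g\|+|\delta\alpha|),\\
|\tilde s|&\le2Pa+3.1\chi\tau|s|+1.02\chi(\|g\|+|\alpha|).
\end{align*}
\end{lemma}

\begin{proof}
The bounds on $\tilde\alpha$ follow from Lemma~\ref{lem:orbit} and $|s|\le\|G\|\le\tau/2$.

In the definition of $\tilde g$, the point $z=\alpha+r\alpha(y-1)$ satisfies $|z|\le4|\alpha|$ and $|z-\alpha|\le5r|\alpha|$. The exponent therefore has modulus at most $20rP|\alpha|\le1/40$. Its derivative in $\alpha$ is at most $20P$, and its derivative in $G$ is at most $1500\,rPN|\alpha|$. Integrating in $r$ gives the bounds on $\tilde g$.

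The bound on $\delta\tilde s$ follows from \eqref{eq:Dy} and \eqref{eq:theta}. Integrating it from the origin, where $|\tilde s|\le2Pa$ by hypothesis, gives the last bound.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:NK}, except (iii).}
Let $\mathcal B$ be the set where
\[
|\alpha|\le1.1a,\qquad\|g\|\le13Pa,\qquad|s|\le17\chi Pa .
\]
On $\mathcal B$ we have $\|G\|\le30\chi Pa$ and $\kappa\chi\tau\le31\eps$, and \eqref{eq:large} holds. Lemma~\ref{lem:Tbounds} shows that $\TT(\mathcal B)\subset\mathcal B$. Applied successively to $\alpha$, $g$ and $s$, it also shows that any fixed point satisfying \eqref{eq:large} lies in $\mathcal B$.

Use the norm $\max\big(100P|\delta\alpha|,\ \|\delta g\|,\ |\delta s|/(4\chi)\big)$. A unit vector has $\|\delta G\|\le5\chi$. The three components of its image are bounded by $2500\eps$, by $0.21+4400\eps$, and by $0.27$. So $\TT$ contracts $\mathcal B$ by a factor $1/2$. This gives a unique fixed point, together with (ii) and (iv).

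The iterates of $(\ha,0,0)$ are real. By \eqref{eq:W} and induction, the corresponding functions $U$ are anti-Herglotz on $(-4,4)$. So is their limit.

Put $x_j=y_j(\alpha,G)$, so that $x_1=1$ and $U(x_{j+1})=|x_j|^d$. As in Section~\ref{sec:setup}, $x_2>-1$. Thus $U(-1)>1$, whereas $U(-3)<3<3^d$. So a suitable $\beta\in(1,3)$ exists, and $f$ is an Epstein map solving \eqref{eq:FC}. The interval $K_j=Y_j([x_2,1])$ has sign $\sigma_j$ and lies at distance at least $0.99|\hx_j|>|\alpha|$ from $0$. Hence $f$ has type $\sigma$.

For (i), equation \eqref{eq:inv} extends $U$ to the disk $|y-1|\le1/(125Pa)$, on which $(\alpha y,G)$ has norm less than $1/80$. There
\[
-\hm U'(y)=\exp\big(s+H(\alpha y,G)-H(\alpha,G)\big),
\]
and so
\[
|\hm U'(y)+1|\le1.02\,(17\chi+4.4|y-1|)\,Pa<0.04 .
\]
Thus $U$ is univalent on this disk, with $|U(y)|\ge0.48|y-1|$, and its image contains $\{|t|<1/(300Pa)\}$. Integrating the last display from $1$ to $y=F(t)$ gives (i).\qed

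\section{Eigenvalue}\label{sec:eig}

We now prove Theorem~\ref{thm:NK}(iii). Write $\mathbf1$ for the constant function. At the fixed point, put
\[
\psi=\frac{D_Gy_1}{D_Gy_1[\mathbf1]},\qquad \lambda_0=\frac{(d-1)\,D_Gy_1[\mathbf1]}{\alpha\,\partial_zy_1}.
\]
By \eqref{eq:Dy}, (ii) and $\chi\tau\le31\eps$, we have $\|\psi\|\le1.01\chi$ and $|\lambda_0/\hat\lambda-1|\le305\eps$.

Since $|\Theta|\le N$, the hypotheses give $\hx_1\ge1-2\eps$. Also $|\Theta|\ge\hx_1/\chi$ and $(d-1)/d\ge1/(2\kappa)$. Hence
\[
|\lambda_0|\ge\frac{0.49}{\kappa\chi a}\ge\frac{0.49N}\eps>29000 .
\]

A variation $v$ of $G$ changes $\alpha$ according to $-(d-1)\,\delta\alpha/\alpha=\lambda_0\psi(v)$. Differentiating \eqref{eq:RG} therefore gives
\[
D\RR\,v=\lambda_0\psi(v)(\mathbf1+e_0)+D_GH[v]\,\mathbf1+D_G\tilde g[v],\qquad
e_0=-\frac{\alpha(\partial_zH\,\mathbf1+\partial_\alpha\tilde g)}{d-1}.
\]
Lemmas~\ref{lem:orbit} and~\ref{lem:Tbounds} yield $\|e_0\|\le28\kappa Pa$, $\|D_GH\|\le4N$ and $\|D_G\tilde g\|\le880NPa$. Set
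\[
e=\mathbf1+e_0,\qquad\psi_1=\psi+\lambda_0^{-1}D_GH,\qquad Qv=D_G\tilde g[v]-D_GH[v]\,e_0 .
\]
Then $D\RR\,v=\lambda_0\psi_1(v)e+Qv$, and
\[
\|Q\|\le\varrho:=1000\eps/\chi^2,\qquad|\psi_1(e)-1|\le23\eps,\qquad\|\psi_1\|\,\|e\|\le1.02\chi .
\]
In the region $|z|>\varrho$, the spectrum of this rank one perturbation of $Q$ consists, with multiplicity, of the roots of
\[
z-\lambda_0\psi_1(e)=\lambda_0\,\psi_1\big(Q(z-Q)^{-1}e\big).
\]
For $|z|\ge3\chi\varrho$, the right side has modulus at most $1.02\chi\varrho|\lambda_0|/(|z|-\varrho)\le0.51|\lambda_0|$. The left side is larger than this on the circle $|z|=3\chi\varrho\le1/10$, and on all large circles.

By Rouch\'e's theorem there is exactly one root $\lambda$ with $|\lambda|>3\chi\varrho$. It is simple, and real by symmetry. It satisfies $|\lambda|\ge0.48|\lambda_0|$, so at $z=\lambda$ the right side is at most $2.2\chi\varrho\le\eps|\lambda_0|$. Thus $|\lambda/\lambda_0-1|\le24\eps$, and (iii) follows.\qed

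\section{Results}\label{sec:results}

\subsection{Every kneading word}

\noindent\emph{Proof of Theorem~\ref{thm:words}.}
Let $n(d)$ be the number of nondegenerate fixed points of type $\sigma$ and degree $d$. Fix $d_0>1$, and let $p=(d_0,U_0)$ be any fixed point of type $\sigma$.

The operator $I-D\RR$ is Fredholm of index $0$. So Lyapunov--Schmidt reduction turns $\RR U=U$, near $p$, into an equation $\Phi(d,\xi)=0$. Here $\Phi:\C\times\C^k\to\C^k$ is a holomorphic germ commuting with conjugation. The nondegenerate solutions are those with $\det\partial_\xi\Phi\ne0$.

Let $\mathcal C_p$ be the union of the irreducible components of $\{\Phi=0\}$ on which this determinant does not vanish identically. It is empty or a complex curve, and it is invariant under conjugation. The function $d$ is nonconstant on each branch, because it is a local coordinate at nondegenerate points.

Consequently, in a small neighborhood $V_p$ of $p$, and for $d\ne d_0$ close to $d_0$, the curve has a constant number $n_p$ of points over $d$. They are all nondegenerate, and they tend to $p$ as $d\to d_0$. For real $d$ the nonreal ones come in conjugate pairs. So the number of real ones is congruent to $n_p$ modulo $2$, on both sides of $d_0$. By Lemma~\ref{lem:open}, the real ones are fixed points of type $\sigma$.

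By Lemma~\ref{lem:compact}, finitely many neighborhoods $V_{p_1},\dots,V_{p_l}$, with distinct centers, contain all fixed points of type $\sigma$ whose degree is close to $d_0$. For $d$ close to $d_0$ the different curves have no common point over $d$, since their points tend to different centers. Hence, on a punctured neighborhood of $d_0$, the number $n(d)$ is finite and
\[
n(d)\equiv n_{p_1}+\dots+n_{p_l}\pmod2 .
\]
This parity is a locally constant function of $d_0$, hence constant on $(1,\infty)$. At $d_0=2$ there is a single fixed point, which is nondegenerate by (S). So the parity is odd, and the degrees at which $n(d)$ is not finite and odd cannot accumulate.\qed

\subsection{Every degree}

\begin{definition}\label{def:regular}
Let $\ell=\log_2m$ and $h=\lfloor\ell-4\log_2\ell\rfloor$, with $m$ large. Extend $\sigma$ periodically, using a third symbol $\sigma_m=C$. Let $k$ be the number of consecutive $L$'s following $\sigma_1=R$. Call $j\in\mathbb Z/m$ \emph{deep} if $\sigma_{j+1}\cdots\sigma_{j+h+1}=RL^h$. The word $\sigma$ is \emph{regular} if:
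\begin{itemize}
\item[(R1)] $k\ge\ell-3\log_2\ell$;
\item[(R2)] distinct deep indices are at distance at least $\ell^2$ in $\mathbb Z/m$;
\item[(R3)] for each $1\le j<m$ there is $1\le i\le3\ell$ with $\{\sigma_i,\sigma_{j+i}\}=\{L,R\}$.
\end{itemize}
\end{definition}

The index $0$ is deep by (R1). The word $RL^{m-2}$ is regular, with $i\le2$ in (R3). The proportion of regular words is estimated in the appendix.

In this subsection $d$ is fixed, and limits are taken along an arbitrary sequence of regular words with $m\to\infty$. The constants $c,C>0$ depend only on $d$ and may change from line to line.

\begin{lemma}\label{lem:exp}
Let $f(x)=F(|x|^d)$ satisfy $f(0)=1$ and $f(\beta)=-\beta<-1$, with $F'/F'(0)\to1$ uniformly on $[0,\beta^d]$. Suppose that $x_j=f^j(0)$ has sign $\sigma_j$ for $1\le j<2m$, $j\ne m$, and that $x_m\to0$. Then $F'(0)\to-2$ and $\beta\to1$. Moreover there is $\Lambda=\Lambda(d)>1$ such that, for large $m$ and $1\le j\le i<m$,
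\[
|x_j|\ge m^{-C},\qquad|(f^j)'(1)|\ge\Lambda^j,\qquad|(f^{i-j})'(x_j)|\ge m^{-C}.
\]
\end{lemma}

\begin{proof}
Put $\mu=-F'(0)$ and $\eta=\beta-1$. Since $x_2<0$, we have $\mu\ge1-o(1)$. The relation $1+\beta=(1+o(1))\mu\beta^d$ then bounds $\beta$. Also
\[
f(x)+\beta=(1+o(1))\,\mu\,(\beta^d-|x|^d)\ge(1-o(1))(1+1/\beta)(\beta-|x|).
\]
The points $x_2,\dots,x_{k+1}$ are negative and $k\to\infty$, so $x_2+\beta\to0$. Thus $\beta\to1$ and $\mu\to2$. For large $m$ we obtain
\begin{equation}\label{eq:near}
f(x)+\beta\ge\tfrac32(\beta-|x|),\qquad|x|^d\le1-f(x)\le3|x|^d,\qquad|f'|\le M:=3d .
\end{equation}

\emph{Distance to the critical point.} Let $\delta=|x_j|$ be the least of $|x_1|,\dots,|x_{m-1}|$, and take $i$ as in (R3). Then
\[
\delta\le|x_i-x_{j+i}|\le3M^{i-1}\delta^d .
\]
Since $i\le3\ell$, this gives $\delta\ge m^{-C}$.

\emph{Close returns are deep.} Fix $B>0$, and suppose that $1\le j<m$ and $|x_j|^d\le B\eta$. By \eqref{eq:near},
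\[
x_{j+2}+\beta\le M(1+3B)\eta\le x_{2+k_1}+\beta
\]
for some $k_1=k_1(B,d)$. As $f$ increases on the negative axis and $k-h\to\infty$, the points $x_{j+2},\dots,x_{j+h+2}$ are negative. A point with negative image has modulus at least $2^{-1/d}-o(1)$. So none of $x_{j+1},\dots,x_{j+h+1}$ is $x_m$, and $j$ is deep.

\emph{Expansion.} Let $\rho(x)=(\beta^2-x^2)^{1/d-1}$. For $0<|x|\le1$,
\[
\frac{|f'(x)|\,\rho(f(x))}{\rho(x)}=(1+o(1))\,2d\left(\frac{\beta^2-x^2}{4(\beta^d-|x|^d)}\right)^{1-1/d}\left(\frac{2|x|^d}{\eta+2|x|^d}\right)^{1-1/d}.
\]
We have $(1-t^2)/(1-t^d)\ge\min(1,2/d)$ on $[0,1)$. So the expression preceding the last factor is at least
\[
(1-o(1))\min\Big(\tfrac d2\,4^{1/d},\,(2d)^{1/d}\Big),
\]
and this minimum exceeds $1$. Choose $B$ large. The expansion at $x_j$ is then at least some $\Lambda_0>1$ when $j$ is not deep. It is at least $c\delta^{d-1}\ge2^{-C\ell}$ when $j$ is deep.

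By (R2), each deep step is preceded by at least $\ell^2-1$ steps that are not deep. So the product of the first $j$ expansions is at least $\Lambda^j$, for any fixed $\Lambda\in(1,\Lambda_0)$. Any product of consecutive expansions is at least $m^{-C}$. The second estimate of the lemma follows, because $\rho(1)$ is the maximum of $\rho$ on $[-1,1]$.

For the third estimate, suppose first that $i\le k+1$. Then every factor $|f'(x_l)|$ is at least $d\,2^{1/d}-o(1)>1$. Suppose next that $i\ge k+2$. By \eqref{eq:near}, $\beta-x_l\ge\delta^d$ whenever $2\le l<m$, and $\beta-|x_l|$ increases at each step that lands on the negative axis. Going back to the last positive point gives $\beta-|x_i|\ge\delta^d$. Hence $\rho(x_j)/\rho(x_i)\ge m^{-C}$.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:degrees}.}
\emph{Existence and enclosures.} By (K), we may take the periodic critical orbit of $q$ as the reference orbit, so that $\hx_1=1$. Lemma~\ref{lem:exp} applies to $q$. It gives $\hm\to2$ and
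\[
a\le\Lambda^{-(m-1)/(d-1)},\qquad N\le m^C,\qquad\min_{j<m}|\hx_j|\ge m^{-C}.
\]
For fixed $j$ we have $\theta_j\to(2d)^{1-j}$, and always $|\theta_j|\le\Lambda^{1-j}$. Hence $\Theta\to2d/(2d-1)$ and $\chi\to1$. So $\eps$ is exponentially small. Theorem~\ref{thm:NK} now gives all three assertions, apart from global uniqueness.

Let $f$ be any fixed point of type $\sigma$. We show in three steps that it satisfies \eqref{eq:large}.

\emph{Step 1: $\alpha\to0$.} The disjoint intervals $K_2<K_3<\dots<K_{k+1}$ lie in $[-1,0]$, so one of them, $K_j$, has length at most $1/k$. If $K_j$ is within $k^{-1/2}$ of $-\beta$, then $|K_2|\le2k^{-1/2}$. Otherwise its cross-ratio in $(-\beta,1)$ is at least $c\sqrt k$. Pulling back $j-2$ times by the Herglotz self-map $-u$ of $(-\beta,1)$ then gives $|K_2|\le Ck^{-1/2}$.

By Lemma~\ref{lem:real}, $u(0)\ge c$, and $|f'|\ge c$ on $K_1\subset(u(0),1]$. Therefore $|\alpha|^d\le C|K_1|\le C|K_2|\to0$.

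\emph{Step 2: $F$ is almost affine.} Suppose that $x_i$ is an end of $T_m$, with $i>k$. By Lemma~\ref{lem:T}, the index $m-i$ is deep. So $i\ge\ell^2$ by (R2), and then (R3) fails for $j=m-i$.

Thus every end of $T_m$ is $\pm\beta$ or a point $x_i$ with $i\le k$. Such a point has $x_{i+1}<0$, that is, $|x_i|>u(0)\ge c$. Hence $J\supset(-c/|\alpha|,c/|\alpha|)$. By (H), $U$ has the form \eqref{eq:G} with $\|g\|=O(|\alpha|)$, and $F'/F'(0)=1+O(|\alpha|)$ on $[0,\beta^d]$.

Lemma~\ref{lem:exp} therefore applies to $f$. By \eqref{eq:alpha}, $|\alpha|\le\Lambda^{-(m-1)/(d-1)}$.

\emph{Step 3: the slope.} Put $\mu=-F'(0)=\hm e^{-s}$, so that
\[
f(x)-q(x)=(\hm-\mu)|x|^d+O(|\alpha|)\qquad\text{on }[-1,1].
\]
Let $A_j$ be the divided difference of $q$ at the points $x_j$ and $\hx_j$, which have the same sign. The inequality $(x^d-y^d)/(x-y)\ge d(xy)^{(d-1)/2}$, for $x,y>0$, gives
\[
|A_j|^2\ge(1-o(1))\,|f'(x_j)\,q'(\hx_j)| .
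\]
So $|A_1\cdots A_j|\ge\Lambda^{j/2}$ for large $m$. We have $x_1=\hx_1$ and
\[
x_{j+1}-\hx_{j+1}=A_j(x_j-\hx_j)+(f-q)(x_j).
\]
Summing this recursion gives
\[
\frac\alpha{A_1\cdots A_{m-1}}=(\hm-\mu)\sum_{j=1}^{m-1}\frac{|x_j|^d}{A_1\cdots A_j}+O(|\alpha|).
\]
By dominated convergence, the sum tends to $-1/(2d-1)\ne0$. Hence $s=O(|\alpha|)$.

Thus $4P|\alpha|+N\|G\|\le m^C|\alpha|\to0$, and \eqref{eq:large} holds for large $m$. Uniqueness follows from Theorem~\ref{thm:NK}(iv).\qed

\subsection{Explicit enclosures}

\noindent\emph{Proof of Theorem~\ref{thm:explicit}.}
Let $d\ge2$, $\hm=2$ and $\sigma=RL^{m-2}$. Take the backward orbit of $0$ as the reference orbit, so that $|\hx_j|^d=(1+|\hx_{j+1}|)/2$. By \eqref{eq:theta},
\[
\frac1{3d}\le\frac{\theta_j}{\theta_{j-1}}\le\frac1{2d}.
\]
Hence $\kappa=\chi=1$, $P\le4/3$ and $N\le4(m-1)/3$.

We have $|\hx_{m-1}|=2^{-1/d}$, and $|\hx_j|^{2d}\ge|\hx_{j+1}|$. So $\prod_j|\hx_j|\ge2^{-2/(2d-1)}$, and
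\[
a\le2^{2/3}(2d)^{-(m-1)/(d-1)},\qquad\eps\le2.83\,(m-1)(2d)^{-(m-1)/(d-1)}.
\]
Under the stated condition, $\eps\le1/30000$, and clearly $|\hx_j|\ge2a$.

The branch $y_1(\cdot,0)$ sends $-1$ to $1$ and $0$ to $\hx_1$. On $[-1,0]$, the modulus of its derivative is largest at $0$. Therefore $d(1-\hx_1)\le d\,a^{d-1}\le2a$, and $\Theta\ge\hx_1(1+1/(3d))\ge1$. All hypotheses of Theorem~\ref{thm:NK} hold. The stated condition is met for $m\ge11$ when $d=2$, and for $m\ge22$ when $d=4$.

For $d=2$, put $\varphi=\pi2^{-m}$. Then $\hx_1=\cos\varphi$, and $\hx_j=-\cos(2^{j-1}\varphi)$ for $j\ge2$. Hence
\[
D_j=-\frac{2^j\sin(2^j\varphi)}{\sin\varphi}\quad(j\ge1),\qquad\ha=-2^{1-m}\sin\varphi,\qquad\theta_j=2^{1-j}\sin\varphi\,\cot(2^{j-1}\varphi).
\]
Since $1/x-x/2\le\cot x\le1/x$ on $(0,\pi/4]$, we get $|\Theta-4/3|\le m\varphi^2$. Moreover
\[
Pa\le\tfrac{8\pi}3\,4^{-m},\qquad\eps\le11.2\,(m-1)\,4^{-m}.
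\]
Substituting into (i)--(iii) gives the stated bounds, using $|z|^2\le25/16$ on $\mathcal E_2$. By (S), this is the only fixed point of its type.\qed

\appendix
\section{Counting the regular words}

Associate with $\sigma$ the cyclic word $w=\sigma R$ of length $m$. By (K), $\sigma$ is determined by the rotation class of $w$, and its initial run of $L$'s is a longest run in $w$. If $\sigma$ is not regular, then $w$ has one of the following rotation invariant properties. For each, we bound its probability for a uniformly random word of large length $m$.

\begin{enumerate}
\item There is no run of $k_*=\lceil\ell-3\log_2\ell\rceil$ letters $L$. Using disjoint blocks, the probability is at most $(1-2^{-k_*})^{\lfloor m/k_*\rfloor}\le e^{-\ell^2/2}$.
\item Two copies of $RL^h$ begin at distance less than $\ell^2$. They cannot overlap, so the probability is at most $m\ell^24^{-h-1}\le\ell^{10}/m$.
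\item Two blocks of length $\lfloor3\ell\rfloor$, at different positions, agree in all but at most one place. The equalities $w_i=w_{i+j}$ involved are independent, because no coset of a nontrivial subgroup of $\mathbb Z/m$ fits inside such a block. So the probability is at most $3\ell m^2\,2^{1-\lfloor3\ell\rfloor}\le12\ell/m$.
\end{enumerate}

All but at most $2^{m/2+1}$ words have $m$ distinct rotations. So there are $O(\ell^{10}2^m/m^2)$ irregular kneading words. Dividing by the count in (K) gives the proportion stated in Theorem~\ref{thm:degrees}.

\begin{thebibliography}{99}
\small
\bibitem{AL} A. Avila and M. Lyubich. The full renormalization horseshoe for unimodal maps of higher degree: exponential contraction along hybrid classes. \emph{Publ. Math. IH\'ES} 114, 2011.
\bibitem{BGM} M. Breden, J. Gonzalez and J. D. Mireles James. Validated enclosure of renormalization fixed points via Chebyshev series and the DFT. arXiv:2409.20457.
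\bibitem{BT} B. Buffoni and J. Toland. \emph{Analytic Theory of Global Bifurcation}. Princeton University Press, 2003.
\bibitem{BOT} A. Burbanks, A. Osbaldestin and J. Thurlby. Rigorous computer-assisted bounds on the period doubling renormalization fixed point and eigenfunctions in maps with critical point of degree 4. \emph{J. Math. Phys.} 62, 2021.
\bibitem{CE} P. Collet and J.-P. Eckmann. \emph{Iterated Maps on the Interval as Dynamical Systems}. Birkh\"auser, 1980.
\bibitem{CEL} P. Collet, J.-P. Eckmann and O. E. Lanford III. Universal properties of maps on an interval. \emph{Comm. Math. Phys.} 76, 1980.
\bibitem{CS} J. Cruz and D. Smania. Renormalization for critical orders close to $2\mathbb N$. arXiv:1001.1271.
\bibitem{Da} E. N. Dancer. Global structure of the solutions of non-linear real analytic eigenvalue problems. \emph{Proc. London Math. Soc.} 27, 1973.
\bibitem{DK} R. Delbourgo and B. G. Kenny. Universality relations. \emph{Phys. Rev. A} 33, 3292--3302, 1986.
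\bibitem{Do} W. F. Donoghue. \emph{Monotone Matrix Functions and Analytic Continuation}. Springer, 1974.
\bibitem{EEW} J.-P. Eckmann, H. Epstein and P. Wittwer. Fixed points of Feigenbaum's type for the equation $f^p(\lambda x)\equiv\lambda f(x)$. \emph{Comm. Math. Phys.} 93, 1984.
\bibitem{Ep} H. Epstein. Existence and properties of $p$-tupling fixed points. \emph{Comm. Math. Phys.} 215, 2000.
\bibitem{FMP} E. de Faria, W. de Melo and A. Pinto. Global hyperbolicity of renormalization for $C^r$ unimodal mappings. \emph{Ann. of Math.} 164, 2006.
\bibitem{GY} I. Gorbovickis and M. Yampolsky. Renormalization for unimodal maps with non-integer exponents. arXiv:1702.01214.
\bibitem{La} O. E. Lanford III. A computer-assisted proof of the Feigenbaum conjectures. \emph{Bull. Amer. Math. Soc.} 6, 1982.
\bibitem{LvS} G. Levin and S. van Strien. Local connectivity of the Julia set of real polynomials. \emph{Ann. of Math.} 147, 1998.
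\bibitem{Ly} M. Lyubich. Feigenbaum--Coullet--Tresser universality and Milnor's hairiness conjecture. \emph{Ann. of Math.} 149, 1999.
\bibitem{Ma} M. Martens. The periodic points of renormalization. \emph{Ann. of Math.} 147, 1998.
\bibitem{Mc} C. T. McMullen. \emph{Renormalization and 3-Manifolds which Fiber over the Circle}. Princeton University Press, 1996.
\bibitem{MS} W. de Melo and S. van Strien. \emph{One-Dimensional Dynamics}. Springer, 1993.
\bibitem{MSS} N. Metropolis, M. L. Stein and P. R. Stein. On finite limit sets for transformations on the unit interval. \emph{J. Combin. Theory Ser. A} 15, 1973.
\bibitem{Su} D. Sullivan. Bounds, quadratic differentials, and renormalization conjectures. In \emph{AMS Centennial Publications}, Vol. II, 1992.
\end{thebibliography}

\end{document}
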